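\documentclass[11pt]{amsart}
\usepackage{palatino}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Pg}{\mathcal{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\OB}{\mathcal{OB}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bA}{\mathbf{A}}
\DeclareMathOperator{\Fib}{Fib}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Int}{int}

\title{Nested pages and the Giroux Correspondence in families}
\author{Claude}
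\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Giroux Correspondence describes the path components of the space of contact structures on a closed $3$--manifold. We extend it to all homotopy groups: this space is weakly homotopy equivalent to the order complex of the space of fibre surfaces, ordered by positive stabilisation. The main step shows that the open books supporting a fixed contact structure, tight or overtwisted, form a weakly contractible complex. It follows that the category of abstract open books and positive stabilisations models the classifying spaces of the contactomorphism groups of all closed contact $3$--manifolds.
\end{abstract}
\maketitle

\section{Introduction}

This paper shows that the Giroux Correspondence in dimension three is the effect on path components of a weak homotopy equivalence. Open books and positive stabilisations therefore describe all families of contact structures on a closed $3$--manifold, as well as the homotopy type of each contactomorphism group.

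Thurston and Winkelnkemper assigned a contact structure to every open book \cite{TW}, and Giroux announced that two open books give isotopic contact structures exactly when positive stabilisations relate them \cite{Gi02}. Licata and V\'ertesi proved this for tight contact structures \cite{LV}. The general case was proved by Breen--Honda--Huang, in all dimensions, and by Licata--Scharitzer--V\'ertesi \cite{BHH,LSV}, and \cite{LV2} shows that the two open books have a common stabilisation. A version for manifolds with convex boundary is due to Honda--Kazez--Mati\'c \cite{HKM}.

Each of these theorems asserts that a sequence of moves exists. None compares two such sequences, and so none detects a loop of contact structures or a contactomorphism. The higher homotopy groups have been studied by other means. Eliashberg--Mishachev showed that the tight contact structures on a ball form a contractible space \cite{EM}. Fern\'andez, Mart\'inez-Aguinaga and Presas extended this to standard handlebodies, and recovered the homotopy type of a contactomorphism group from the space of Legendrian embeddings of a suitable graph \cite{FMP}. In the description given here, one side involves no contact geometry at all.

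Let $M$ be a closed, connected, oriented $3$--manifold and let $\Xi(M)$ be its space of positive cooriented contact structures. A \emph{fibre surface} is the closure of a page of an open book, and we denote the space of fibre surfaces in $M$ by $\Fib(M)$. Write $F<F'$ if $F'$ is obtained from $F$ by plumbing some number of positive Hopf bands, possibly none, and adding a collar. The \emph{order complex} $|\Fib(M)|$ has a $p$--simplex for each chain $F_0<\dots<F_p$, and it is topologised so that chains may move by isotopy. Its path components are the positive stabilisation classes of open books.

\begin{mainthm}[Giroux Correspondence in families]\label{thm:A}
The spaces $\Xi(M)$ and $|\Fib(M)|$ are connected by $\Diff(M)$--equivariant weak homotopy equivalences. The induced bijection of path components is the Giroux Correspondence.
\end{mainthm}

For a contact structure $\xi$, let $\Pg(M,\xi)\subset\Fib(M)$ be the space of pages of open books supporting $\xi$; see Definition~\ref{def:page}. The uniqueness theorems above say that $|\Pg(M,\xi)|$ is connected. We deduce Theorem~\ref{thm:A} from the following strengthening.

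\begin{mainthm}\label{thm:B}
For every closed connected contact $3$--manifold $(M,\xi)$, the complex $|\Pg(M,\xi)|$ is weakly contractible.
\end{mainthm}

Dividing by diffeomorphisms gives a statement about mapping classes of surfaces. Let $\OB$ be the category whose objects are abstract open books $(S,\varphi)$ with $\chi(S)<0$, and whose morphisms are isotopy classes of embeddings that exhibit the target as an iterated positive stabilisation of the source. This is an ordinary category, with no topology.

\begin{mainthm}\label{thm:C}
There is a weak homotopy equivalence
\[
B\OB\;\simeq\;\coprod_{(M,\xi)}B\Cont(M,\xi),
\]
where $(M,\xi)$ runs over the contactomorphism classes of closed connected contact $3$--manifolds.
\end{mainthm}

In particular, every contact mapping class group in dimension three is a fundamental group of $\OB$ (Corollary~\ref{cor:mcg}). As another example, $\Cont(S^3,\xi_{\mathrm{std}})\simeq U(2)$ by \cite{EM,Ha83}, so the component of $B\OB$ containing the right-handed trefoil is a model for $BU(2)$.

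We do not give a new proof of the classical correspondence. Its relative form, stated as Theorem~\ref{thm:rel}, is the base of an induction on connectivity, in which we consider the pages lying above a given finite collection of pages. One would like to contract a sphere of such pages by stabilising each of them together with one fixed page. This fails, because the skeleta of the moving pages cross the skeleton of the fixed one. Instead we construct a second sphere that is made from finitely many pages, is visibly null-homotopic, and avoids the skeleta of the first sphere at every parameter. The inductive hypothesis then provides a family of common stabilisations, and this is a homotopy between the two spheres.

We use microfibrations in the manner of Weiss and Galatius--Randal-Williams \cite{We,GRW}; they were applied to convex surfaces in \cite{FMP}. Theorem~\ref{thm:C} is analogous to Mn\"ev's description of the classifying space of a group of PL homeomorphisms by a category of cell decompositions \cite{Mn}.

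\subsection{Reading guide and open questions}
Section~\ref{sec:background} fixes definitions and states the results we quote. Section~\ref{sec:skeleta} explains how to shrink surfaces, merge them, and put their skeleta in general position. Theorem~\ref{thm:B} is proved in Section~\ref{sec:contr}, in a relative form. Theorems~\ref{thm:A} and~\ref{thm:C} follow in Sections~\ref{sec:GC} and~\ref{sec:abstract}, and only these two depend on \cite{EM,FMP}.

Our general position argument uses the dynamics of flows on surfaces, and it takes no account of symmetry. This leaves two questions.

\begin{question}
Does Theorem~\ref{thm:B} hold for the strongly Weinstein open books of \cite{BHH} in higher dimensions?
\end{question}

\begin{question}
Does Theorem~\ref{thm:B} hold for real open books? Connectedness in this setting was conjectured by \"Ozt\"urk and Salepci \cite{OS}.
\end{question}

\section{Background}\label{sec:background}

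We assume familiarity with convex surface theory \cite{Gi91}. Diffeomorphisms preserve orientation and contactomorphisms preserve coorientation. Unless stated otherwise, a \emph{surface} in $M$ is compact, oriented and smoothly embedded, with no closed components. It may be disconnected or empty, and inclusions of surfaces respect orientation. Surfaces are unparametrised, and they form a metrisable space in the $C^\infty$ topology. By isotopy extension, $\Diff(M)$ acts with local sections on the space of tuples $(F_0,\dots,F_p)$ with $F_{i-1}\subset\Int F_i$. By Gray's theorem, it also acts with local sections on $\Xi(M)$.

\subsection{Stabilisation}\label{sec:stab}
An \emph{abstract open book} $(S,\varphi)$ is a compact connected oriented surface with non-empty boundary, together with a mapping class relative to $\partial S$. A \emph{positive stabilisation} of it is a pair $(S\cup b,\tau_c\varphi)$, where $b$ is a $1$--handle and $\tau_c$ is the right-handed Dehn twist about a curve meeting the cocore of $b$ once. Since $\tau_c\varphi=\varphi\tau_{\varphi^{-1}(c)}$, the twist may be written on either side.

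\begin{definition}
An embedding $e\colon S\to\Int S'$ is a \emph{stabilising embedding} $(S,\varphi)\to(S',\varphi')$ if it is isotopic to the inclusion of $S$ in the result of $n\geq0$ positive stabilisations, followed by a diffeomorphism onto $S'$ which conjugates the resulting monodromy to $\varphi'$. For fibre surfaces, $F<F'$ means that $F\subset\Int F'$ and the inclusion is a stabilising embedding.
\end{definition}

The relation $<$ is transitive, and it is invariant under diffeomorphisms and under isotopies of nested pairs. We use two classical facts. A diffeomorphism of fibre surfaces extends to the ambient manifolds if and only if it conjugates the monodromies. The image of a stabilising embedding of $(S,\varphi)$ in a fibre surface is a fibre surface with monodromy $\varphi$ \cite{St}. We also need to know that stabilisations commute; compare \cite{LV2}.

\begin{lemma}\label{lem:square}
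Two stabilising embeddings with the same source can be completed to a square of stabilising embeddings that commutes up to isotopy.
\end{lemma}

\begin{proof}
Write two single stabilisations as $(S\cup b_1,\tau_{c_1}\varphi)$ and $(S\cup b_2,\varphi\tau_{c_2})$, with disjoint attaching regions. Then $(S\cup b_1\cup b_2,\tau_{c_1}\varphi\tau_{c_2})$ is a single stabilisation of each. In general, fill in a grid of such squares.
\end{proof}

\subsection{Ribbons and pages}\label{sec:ribbons}
A surface $F\subset(M,\xi)$ is a \emph{ribbon} if $\partial F$ is positively transverse to $\xi$ and $\xi$ has a contact form whose restriction $\lambda$ to $F$ satisfies $d\lambda>0$. These are the Liouville hypersurfaces of \cite{Av}. The condition is open in the pair $(\xi,F)$.

Flowing a slight enlargement of $F$ along the Reeb field and rounding corners gives a \emph{standard neighbourhood} $N(F)$, on which the form is $dz+\lambda$. It is tight, and its boundary is convex with dividing set parallel to $\partial F$. If $Z$ is the Liouville field of $\lambda$, then $-z\partial_z-Z$ extends to a contact vector field on $M$. Its flow $\psi_u$, $u\geq0$, moves $F$ into itself along the characteristic foliation, and it eventually carries $N(F)$ into any given neighbourhood of $F$. Consequently, $\xi$ is tight on $M\setminus F$ if and only if it is tight on $M\setminus N(F)$.

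\begin{definition}\label{def:page}
A \emph{page} of $\xi$ is a ribbon $F$ such that $F$ is a fibre surface and $\xi$ is tight on $M\setminus F$. The space of pages is $\Pg=\Pg(M,\xi)$.
\end{definition}

Equivalently, $\partial N(F)$ is a convex Heegaard surface in the sense of \cite[Proposition~3.3]{LV}. This is Torisu's criterion for the open book of $F$ to support $\xi$ \cite{To}.

\begin{lemma}\label{lem:open}
Among the pairs $(\xi,F)$ for which $F$ is a ribbon, being a page is a locally constant condition.
\end{lemma}

\begin{proof}
By Gray's theorem we may fix $\xi$. If $F'$ is close to $F$, there are standard neighbourhoods with $F'\subset N(F)$ and $F\subset N(F')$. Tightness of either complement then implies tightness of the other.
\end{proof}

The next result is needed only in Section~\ref{sec:GC}. A \emph{product disc} is a compressing disc whose boundary meets the dividing set twice.

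\begin{theorem}[{\cite{To}, \cite[Theorem~1.4.1]{FMP}}]\label{thm:FMP}
Fix a germ of a contact structure along the boundary of a handlebody $H$. Suppose that $\partial H$ is convex, and that a system of product discs with Legendrian boundary cuts $H$ into a ball with connected dividing set. Then the space of tight contact structures on $H$ with this germ is weakly contractible.
\end{theorem}

Here Torisu shows that the space is non-empty and connected. The vanishing of the higher homotopy groups is proved in \cite{FMP}, using \cite{EM}.

\subsection{Partial open books}
Let $W$ be a compact connected contact $3$--manifold with non-empty convex boundary, whose positive and negative regions have equal Euler characteristic. A Legendrian graph $G\subset W$ with its endpoints on the dividing set \emph{defines a partial open book} if the complement of its standard neighbourhood is a tight handlebody that is cut into balls by product discs. A positive stabilisation adds to $G$ a Legendrian push-off of a properly embedded arc in the positive region of the boundary of this handlebody.

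\begin{theorem}[Relative Giroux Correspondence]\label{thm:rel}
Some Legendrian graph in $W$ defines a partial open book. Any two partial open books arising in this way are related by isotopies, positive stabilisations and their inverses.
\end{theorem}

This is \cite[Theorems~1.1 and~1.2 and Section~3]{HKM}; see also \cite{EO} and \cite[Section~1.2]{BHH}. We translate it into the language of ribbons.

\begin{definition}
A pair $(R,\bF)$ is \emph{admissible} if $R$ is a ribbon and $\bF$ is a finite set of pages contained in $\Int R$. Either may be empty. Set
\[
\Pg(R,\bF)=\{C\in\Pg : R\subset C\text{ and }F<C\text{ for all }F\in\bF\}.
\]
\end{definition}

This is a closed subspace of $\Pg$, because the condition $F<C$ is locally constant among the pages containing $R$.

\begin{proposition}\label{prop:base}
If $(R,\bF)$ is admissible, then $\Pg(R,\bF)$ is non-empty.
\end{proposition}

\begin{proof}
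We recall the standard dictionary. Let $Q$ be a non-empty ribbon and let $W=M\setminus\Int N(Q)$. Attaching contact $0$-- and $1$--handles to $N(Q)$ along a Legendrian graph $G\subset W$ gives a standard neighbourhood of a ribbon $Q_G$, obtained by attaching the corresponding $0$-- and $1$--handles to $Q$. Conversely, suppose that $Q$ lies in the interior of a ribbon $Q'$. By Stokes' theorem, each component of $Q'\setminus Q$ meets $\partial Q'$, so $Q'$ is built from $Q$ with $0$-- and $1$--handles. Legendrian realisation of their cores isotopes $Q'$, through ribbons containing $Q$, to some $Q_G$. The ribbon $Q_G$ is a page exactly when $G$ defines a partial open book. An isotopy or a positive stabilisation of this partial open book has the same effect on the page $Q_G$, and it respects the subsurface $Q$ up to isotopy.

The first half of Theorem~\ref{thm:rel} now shows that every ribbon lies in a page. For the empty ribbon, apply it to a small disc.

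Next, suppose that $F\subset\Int F'$ are both pages. We claim that some page $C$ satisfies $F<C$ and $F'<C$. Take $Q=F$ in the dictionary. Both $F'$ and a single stabilisation of $F$ come from partial open books of $W$. By Theorem~\ref{thm:rel}, $F$ and $F'$ are therefore joined by a zigzag of stabilising embeddings that respects the subsurface $F$. Lemma~\ref{lem:square} reduces the zigzag to two stabilising embeddings $e\colon F\to S$ and $e'\colon F'\to S$, with $e'|_F$ isotopic to $e$. Any abstract positive stabilisation of a page is realised by a larger page, by attaching a contact $1$--handle along a Legendrian push-off of the stabilising arc \cite[Lemma~3.8]{LV}. So we may take $e'$ to be the inclusion of $F'$ in a page $C$. The inclusion of $F$ in $C$ is then isotopic to $e$, which proves the claim.

Finally, let $\bF=\{F_1,\dots,F_m\}$ and choose a page $C_0\supset R$. Applying the claim to $F_i\subset\Int C_{i-1}$ for each $i$ in turn gives pages $C_i$ with $F_i<C_i$ and $C_{i-1}<C_i$. Then $C_m\in\Pg(R,\bF)$.
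\end{proof}

\subsection{Order complexes}
Let $P$ be a metrisable space with a strict partial order, and let $N_p(P)\subset P^{p+1}$ be the space of chains $x_0<\dots<x_p$. The order complex $|P|$ is the quotient of $\coprod_pN_p(P)\times\Delta^p$ by the face identifications. We write its points as convex combinations $\sum t_ix_i$, that is, as probability measures on $P$ supported on finite chains.

\begin{lemma}\label{lem:cont}
A map $f$ from a compact metric space to $|P|$ is continuous if and only if it is weakly continuous as a family of measures and the supports of its values lie in a compact subset of $\coprod_pN_p(P)$.
\end{lemma}

\begin{proof}
The complex $|P|$ injects continuously into the Hausdorff space of measures. The simplices indexed by a compact set of chains have compact union, so on this union the injection is an embedding. This proves sufficiency. For necessity, a sequence in $|P|$ whose supports have no convergent subsequence is closed and discrete, as one sees in each $N_p(P)\times\Delta^p$. It cannot lie in the compact image of $f$.
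\end{proof}

In particular, if $P'\subset P$ is closed, then $|P'|$ has the same weak homotopy type as its image in $|P|$.

\begin{lemma}\label{lem:form}
Let $K$ be a finite simplicial complex. Every map $K\to|P|$ is homotopic to one of the form
\[
f(s)=\sum_i\rho_i(s)A_i(s).
\]
Here $\{\rho_i\}$ is a finite partition of unity, $\rho_i$ is supported in a compact subpolyhedron $K_i$, and $A_i\colon K_i\to P$ is continuous. One of the relations $A_i<A_j$, $A_i=A_j$, $A_j<A_i$ holds throughout $K_i\cap K_j$.
\end{lemma}

\begin{proof}
Let $N^+_\bullet$ be the simplicial space obtained by freely adding degenerate chains to $N_\bullet(P)$. Its realisation is $|P|$, and evaluation is a weak equivalence to $|P|$ from the realisation of the simplicial set $n\mapsto\operatorname{Map}(\Delta^n,N_n^+)$. After subdividing $K$, we may assume that $f$ comes from a simplicial map to this simplicial set. Then $f=\sum_vt_vA_v$, where $t_v$ is the barycentric coordinate of the vertex $v$ and $A_v$ is continuous on the open star of $v$. The relation between $A_v$ and $A_w$ is determined by the edge $vw$. For small $\varepsilon>0$, put $K_v=\{t_v\geq\varepsilon\}$ and deform the weights linearly to the normalisations of $\max(t_v-\varepsilon,0)$.
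\end{proof}

A map $E\to B$ is a \emph{microfibration} if, for every homotopy $D^m\times[0,1]\to B$, each lift over $D^m\times\{0\}$ extends to a lift over some $D^m\times[0,\varepsilon]$. As usual, $(-1)$--connected means non-empty.

\begin{proposition}[{\cite[Proposition~2.6]{GRW}, \cite{We}}]\label{prop:micro}
If the fibres of a microfibration are $n$--connected, then so are its homotopy fibres. In particular, a microfibration with weakly contractible fibres is a weak equivalence.
\end{proposition}

\section{Skeleta of ribbons}\label{sec:skeleta}

Fix $\xi$, a contact form $\alpha$ and a Riemannian metric on $M$. On a surface $F$ with area form $\mu$, define the vector field $X$ by $\iota_X\mu=\alpha|_F$, and let $\theta_t$ be its flow. The field $X$ directs the characteristic foliation, and two surfaces carry the same field wherever they coincide. A surface is a ribbon exactly when $X$ points outwards along its boundary and $\mathcal{L}_X\omega>0$ for some positive area form $\omega$.

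\subsection{Shrinking}
For a ribbon $F$ and $t\geq0$, set
\[
F^t=\theta_{-t}(F),\qquad \Sk(F)=\bigcap_{t\geq0}F^t.
\]
The \emph{skeleton} $\Sk(F)$ consists of the points whose forward orbits never leave $F$. It is a compact invariant subset of $\Int F$. It has measure zero in $F$, since $\theta_{-t}$ contracts area exponentially. The ribbon $F^t$ depends continuously on $(F,t)$, so the condition $x\in\Sk(F)$ is closed in $(F,x)$.

If $F$ is a page, then so is $F^t$, and $F^t<F$ for $t>0$. Shrinking two ribbons for the same time preserves both $\subset$ and $<$. Writing $\bF^t=\{F^t:F\in\bF\}$, we have $\Pg(R,\bF)\subset\Pg(R^t,\bF^t)$.

\begin{lemma}\label{lem:shrink}
A map to $|\Pg(R,\bF)|$ that is null-homotopic in $|\Pg(R^t,\bF^t)|$ is null-homotopic.
\end{lemma}

\begin{proof}
Let $\psi_u$ be the contact flow associated to $R$ in Section~\ref{sec:ribbons}. For large $u$ we have $\psi_u(R)\subset R^t$, and $\psi_u(F)$ is the complement of a collar in $F^t$ for each $F\in\bF$. Thus
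\[
\Pg(R,\bF)\subset\Pg(R^t,\bF^t)\subset\Pg(\psi_uR,\psi_u\bF).
\]
For $0\leq v\leq u$, the map $\psi_v$ sends the first space to the third and preserves the order. The composite inclusion of order complexes is therefore homotopic to the homeomorphism induced by $\psi_u$.
\end{proof}

\subsection{Merging}
\begin{definition}
Two ribbons are \emph{compatible} if they coincide, as oriented surfaces, near each point where their skeleta meet.
\end{definition}

Let $F_1,\dots,F_n$ be pairwise compatible. By compactness, the following holds for all large $T$:
\begin{equation}\label{eq:overlap}
F_i\text{ and }F_j\text{ coincide near each point of }F_i^T\cap F_j^T,\text{ for all }i,j.
\end{equation}
Then $\Sigma=\bigcup_i\Int F_i^T$ is an embedded open surface, in which each $\Int F_i^T$ is open. Fix a smooth function $\beta$ with $\beta=0$ on $(-\infty,1]$, $\beta'>0$ on $(1,2)$ and $\beta=1$ on $[2,\infty]$. Define $h_i\colon\Sigma\to[0,1]$ by
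\[
h_i(x)=\beta\big(\sup\{t:x\in F_i^t\}-T\big)
\]
on $\Int F_i^T$, and by $h_i=0$ elsewhere. The \emph{merger} of the $F_i$ at time $T$ is
\[
S=\{x\in\Sigma: h_1(x)+\dots+h_n(x)\geq\tfrac12\}.
\]
For fixed $T$, enlarging the collection enlarges the merger.

\begin{lemma}\label{lem:merge}
The merger $S$ is a ribbon. It contains each $F_i^{T+2}$ in its interior, and $\Sk(S)=\bigcup_i\Sk(F_i)$. A ribbon compatible with every $F_i$ is compatible with $S$.
\end{lemma}

\begin{proof}
The function $h_i$ is smooth, is supported in $F_i^{T+1}$, and equals $1$ on $F_i^{T+2}$. Moreover $Xh_i\leq0$, with strict inequality where $0<h_i<1$. Hence $\frac12$ is a regular value of $\sum h_i$, the surface $S$ is compact, and $X$ points outwards along $\partial S$.

The backward orbit of a point of $S$ stays in a single $F_i$, where the flow contracts area exponentially. So $\theta_{-u}^*\mu<\mu$ on $S$ for some large $u$. The area form $\omega=\int_0^u\theta_{-t}^*\mu\,dt$ satisfies $\mathcal{L}_X\omega=\mu-\theta_{-u}^*\mu>0$, so $S$ is a ribbon.

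A forward orbit that remains in $S$ meets some $F_i^{T+1}$ at arbitrarily late times. It then lies entirely in $F_i$, and hence in $\Sk(F_i)$. This identifies $\Sk(S)$. The last assertion follows because $S$ coincides with $F_i$ near $\Sk(F_i)$.
\end{proof}

\subsection{General position}
\begin{lemma}\label{lem:gp}
Let $S$ be a ribbon and let $E_1,\dots,E_r$ be ribbons compatible with $S$. Let $C$ be a ribbon that contains $S^t$ for large $t$. Then for all sufficiently large $t$, there are ribbons $C'\supset S^t$ arbitrarily close to $C$ such that
\[
\Sk(C')\cap\Sk(E_i)\subset\Sk(S)\quad\text{for every }i.
\]
Any such $C'$ is compatible with every $E_i$.
\end{lemma}

\begin{proof}
The last assertion holds because $C'$ coincides with $S$ near $\Sk(S)$. Choose $t$ so large that $S^t\subset\Int C$ and each $E_i$ coincides with $S$ near every point of $S^t\cap\Sk(E_i)$. Put $Y=\bigcup_i\Sk(E_i)$. A point of $\Sk(C')\cap Y$ that lies in $S^t\setminus\Sk(S)$ flows forward to a point of $\Sk(C')\cap Y\cap\partial S^t$. It therefore suffices to make the compact set
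\[
L=\Sk(C')\setminus\Int S^t
\]
disjoint from $Y$.

We make three small perturbations of $C$. The first two prescribe a small change of $\alpha|_C$ supported away from $S^t$. To realise such a change by a small isotopy of $C$ fixing $S^t$, extend it to a small change of $\alpha$ supported away from $S^t$ and apply Gray's theorem.

First, the characteristic foliation is transverse to the boundary of the orientable surface $C\setminus\Int S^t$. By Peixoto's density theorem \cite{Pe}, a small change in the interior of this surface makes the foliation Morse--Smale there. The divergence is still positive, so no zero or closed orbit is attracting. Thus $L$ is a finite union of zeros, closed orbits and stable separatrices of saddles. In particular, $L\cap\partial S^t$ is finite.

Second, $Y\cap\partial S^t$ has measure zero in $\partial S^t$. Indeed, near a point of $\Sk(E_i)$ the curve $\partial S^t$ is a transversal to the flow in $E_i$, and $\Sk(E_i)$ is an invariant null set. Change the foliation in a thin collar just outside $S^t$, so that the holonomy across the collar is composed with a small rotation. For almost every rotation, the finite set $L\cap\partial S^t$ misses $Y$.

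Third, the compact set $L\cap Y$ is now disjoint from $S^t$. Choose contact vector fields $V_1,\dots,V_N$ that are supported away from $S^t$ and span $TM$ along $L\cap Y$. For $u\in\mathbb{R}^N$, let $\Phi_u$ be the composite of their flows for times $u_1,\dots,u_N$. There is a neighbourhood $O$ of $L\cap Y$ such that, for small $u$, the set $\Phi_u(L\setminus O)$ misses $Y$ and $u\mapsto\Phi_u(x)$ is a submersion for each $x\in O$. For each $i$ and each orbit $\ell\subset L$, viewed as an immersed manifold,
\[
I=\{(u,x): u\text{ is small},\ x\in\ell\cap O,\ \Phi_u(x)\in\Int E_i\}
\]
is a manifold of dimension at most $N$ that maps submersively to $E_i$. The preimage of $\Sk(E_i)$ has measure zero in $I$, so its projection to $\mathbb{R}^N$ has measure zero. Hence $\Phi_u(L)\cap Y=\emptyset$ for almost every small $u$. Contactomorphisms preserve characteristic foliations, and therefore skeleta, so applying $\Phi_u$ completes the construction.
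\end{proof}

\section{Contractibility of the complex of pages}\label{sec:contr}

Theorem~\ref{thm:B} is the case $R=\emptyset$ of the following result.

\begin{theorem}\label{thm:contr}
For every admissible pair $(R,\bF)$, the complex $|\Pg(R,\bF)|$ is weakly contractible.
\end{theorem}

Fix $k\geq0$, put $K=S^k$, and consider a map
\[
f=\sum_i\rho_iA_i\colon K\to|\Pg(R,\bF)|
\]
in the form given by Lemma~\ref{lem:form}. Let $\Pg_\infty=\bigcup_t\Pg(R^t,\bF^t)$. Every $D\in\Pg_\infty$ is compatible with $R$, and we define
\[
U(D)=\{s\in K:\Sk(A_i(s))\cap\Sk(D)=\Sk(R)\text{ whenever }s\in K_i\}.
\]
Suppose that $R^t\subset D$. A common point of the two skeleta in $R^t\setminus\Sk(R)$ flows forward to a common point on $\partial R^t$. The equality defining $U(D)$ is therefore equivalent to the open condition
\[
\Sk(A_i(s))\cap\Sk(D)\subset\Int R^t.
\]
It follows that $U(D)$ is open. Furthermore, a compact subset of $U(D)$ lies in $U(D')$ for all $D'\supset R^t$ close enough to $D$.

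\subsection{A comparison family}
We first approximate $K$ by a finite pattern of pages whose skeleta avoid those of the $A_i$. The successively finer covers in the proof are a standard device in selection theory; compare \cite{Us}. Write $\St(\sigma)$ for the closed star of a simplex $\sigma$.

\begin{lemma}\label{lem:comp}
There are a triangulation of $K$ in which each $K_i$ is a subcomplex, a page $D_\sigma\in\Pg_\infty$ for each simplex $\sigma$, and a page $D_\infty\in\Pg_\infty$, such that
\begin{enumerate}
\item the pages $D_\sigma$ are pairwise compatible;
\item $\St(\sigma)\subset U(D_\sigma)$;
\item $D_\tau<D_\sigma$ whenever $\tau$ is a proper face of $\sigma$;
\item $D_\sigma<D_\infty$ for every $\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $j=0,\dots,k$ we construct finitely many pages $D\in\Pg_\infty$ \emph{of level $j$}, each equipped with a compact set $V_D\subset U(D)$, so that the following hold.
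\begin{itemize}
\item[(a)] The pages of all levels are pairwise compatible.
\item[(b)] At each level, the interiors of the sets $V_D$ cover $K$.
\item[(c)] If $D$ has lower level than $D'$ and $V_D\cap V_{D'}\neq\emptyset$, then $D<D'$.
\end{itemize}
Shrinking a page affects neither compatibility nor the set $U(D)$. We may therefore shrink all the pages constructed so far for a common time whenever we wish.

Suppose that the levels below $j$ have been constructed, and fix $s\in K$. Let $S_s$ be a merger of $R$ and those lower level pages $D$ for which $s\in V_D$. By Lemma~\ref{lem:merge} and Proposition~\ref{prop:base}, there is a page $C_s\in\Pg_\infty$ containing $S_s$ such that
\begin{equation}\label{eq:dominate}
D^t<C_s\text{ for large }t,\text{ whenever $D$ has lower level and }s\in V_D.
\end{equation}
Both \eqref{eq:dominate} and membership of $\Pg_\infty$ survive small perturbations of $C_s$ relative to a shrinking of $S_s$.

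If $s\in K_i$, then $\Sk(A_i(s))\cap\Sk(S_s)=\Sk(R)$, because $s\in U(D)$ for each page $D$ in the merger. In particular, $A_i(s)$ is compatible with $S_s$. Apply Lemma~\ref{lem:gp} to $S_s$, $C_s$ and these ribbons $A_i(s)$. After the perturbation, $s\in U(C_s)$. Choose a compact neighbourhood $V_s\subset U(C_s)$ of $s$ that misses every lower level set $V_D$ not containing $s$.

Select points $s_1,\dots,s_n$ such that the interiors of the $V_{s_m}$ cover $K$. We now perturb $C_{s_1},\dots,C_{s_n}$ once more, in this order, to make each compatible with its predecessors and with all pages of lower level. At the $m$th step, these earlier pages are compatible with $R$ and with every lower level page, and hence with $S_{s_m}$. So Lemma~\ref{lem:gp} provides the perturbation, and we take it small enough to keep $V_{s_m}\subset U(C_{s_m})$. The pages $C_{s_m}$, with the sets $V_{s_m}$, form level $j$. Conditions (a) and (b) hold. By \eqref{eq:dominate} and the choice of $V_{s_m}$, condition (c) holds once the lower levels have been shrunk sufficiently.

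When all levels have been built, merge all their pages with $R$ and apply Proposition~\ref{prop:base}. After a final shrinking, this gives a page $D_\infty$ above all the others. Triangulate $K$ so that the $K_i$ are subcomplexes and every closed star lies in a set $V_D$ of each level. For a $j$--simplex $\sigma$, let $D_\sigma$ be a page of level $j$ with $\St(\sigma)\subset V_{D_\sigma}$. Then (3) follows from (c).
\end{proof}

\subsection{Common stabilisation in families}
\begin{proof}[Proof of Theorem~\ref{thm:contr}]
We prove by induction on $k$ that $|\Pg(R,\bF)|$ is $k$--connected for all admissible pairs at once. The case $k=-1$ is Proposition~\ref{prop:base}. Let $k\geq0$ and assume the statement for $k-1$. We must show that the map $f$ above is null-homotopic. By Lemma~\ref{lem:shrink}, we may work in $|\Pg(R^u,\bF^u)|$ with $u$ as large as we please.

Apply Lemma~\ref{lem:comp}. Let $g$ be the map from $K$ that sends the barycentre of each simplex $\sigma$ to $D_\sigma$ and is affine on the barycentric subdivision. Coning to $D_\infty$ shows that $g$ is null-homotopic. We will show that $f\simeq g$.

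For a closed simplex $\sigma$ and $s\in\sigma$, consider the collection of pages
\[
\bA_\sigma(s)=\{A_i(s):\sigma\subset K_i\}\cup\{D_\tau:\sigma\subset\St(\tau)\},
\]
indexed by $i$ and $\tau$. It contains the supports of $f(s)$ and $g(s)$, and it grows when $\sigma$ is replaced by a face.

Fix $t$ with $R^t\subset D_\tau$ for all $\tau$. We claim that a single $T>0$ satisfies \eqref{eq:overlap} for all these collections. For two pages $D_\tau$, this follows from Lemma~\ref{lem:comp}(1). Two pages $A_i(s)$ and $A_j(s)$ are nested or equal. For a mixed pair, Lemma~\ref{lem:comp}(2) and compactness give
\[
A_i(s)^T\cap D_\tau^T\subset\Int R^t\quad\text{for all }s\in K_i\cap\St(\tau)
\]
when $T$ is large, and both pages contain $R^t$. This proves the claim.

Let $S_\sigma(s)$ be the merger of $\bA_\sigma(s)$ at time $T$. In each of the three cases, the neighbourhoods on which two pages coincide can be chosen locally independent of $s$. Near any point, $S_\sigma(s)$ is thus cut out of one of the pages by a regular inequality that varies continuously. So $S_\sigma(s)$ is a continuous family of ribbons over $\sigma$. Define
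\[
E_\sigma=\big\{(s,c)\in\sigma\times|\Pg| : c\in|\Pg\big(S_\sigma(s),\bA_\sigma(s)^{T+2}\big)|\big\}.
\]
If $\sigma'$ is a face of $\sigma$, then $E_{\sigma'}\subset E_\sigma$. By the inductive hypothesis, the fibres of $E_\sigma\to\sigma$ are $(k-1)$--connected.

This projection is a microfibration. To see this, choose a continuous family of diffeomorphisms $\Phi_s$ of $M$, $s\in\sigma$, such that $\Phi_s^{-1}S_\sigma(s)$ is constant. Let $s(y,v)$ be a homotopy in $\sigma$, with $y\in D^m$, and let $c(y)$ be a lift at $v=0$. Put
\[
\Psi_{y,v}=\Phi_{s(y,v)}\Phi_{s(y,0)}^{-1}.
\]
By Lemma~\ref{lem:cont}, the pages $C$ in the supports of the $c(y)$ lie in a compact set. By Lemma~\ref{lem:open}, all the surfaces $\Psi_{y,v}C$ are pages for $v$ less than some $\varepsilon>0$. If $C$ is in the support of $c(y)$, then $\Psi_{y,v}C$ contains $S_\sigma(s(y,v))$. It lies above each page of $\bA_\sigma(s(y,v))^{T+2}$, because $<$ is invariant under isotopy of nested pairs. Hence $\Psi_{y,v}c(y)$ is the required lift.

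Since $\sigma$ is contractible, Proposition~\ref{prop:micro} shows that $E_\sigma$ is $(k-1)$--connected. As $\dim K=k$, we can now construct, one simplex at a time in order of dimension, a map
\[
(r,c)\colon K\to K\times|\Pg|
\]
that sends each $\sigma$ into $E_\sigma$. The map $r$ preserves every simplex, so it is homotopic to the identity.

Let $f'$ and $g'$ be obtained from $f$ and $g$ by shrinking every page for time $T+2$. They are homotopic to $f$ and $g$. Every page in the support of $c(s)$ lies above every page in the supports of $f'(r(s))$ and $g'(r(s))$. The straight lines
\[
(1-v)\,f'(r(s))+v\,c(s)\qquad\text{and}\qquad(1-v)\,g'(r(s))+v\,c(s)
\]
therefore lie in $|\Pg(R^u,\bF^u)|$ for large $u$. They are continuous in $(s,v)$ by Lemma~\ref{lem:cont}, since the conditions that $E_\sigma$ imposes on a parameter and a page are closed. Thus
\[
f\simeq f'\circ r\simeq c\simeq g'\circ r\simeq g,
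\]
and $f$ is null-homotopic.
\end{proof}

\section{Proof of the Giroux Correspondence in families}\label{sec:GC}

Theorem~\ref{thm:B} fixes the contact structure and varies the pages. We now fix the pages and vary the contact structure.

\begin{lemma}\label{lem:fibre}
Let $F_0<\dots<F_p$ be fibre surfaces in $M$. The space $\Xi(F_\bullet)$ of contact structures for which every $F_i$ is a page is weakly contractible.
\end{lemma}

\begin{proof}
The surface $F_0$ is a page of some contact structure \cite{TW}. Realising the successive stabilisations, as in Proposition~\ref{prop:base}, gives a chain of pages abstractly isomorphic to $F_\bullet$. The isomorphism extends to a diffeomorphism of $M$, so $\Xi(F_\bullet)$ is non-empty.

Write $F=F_p$. Let $\Xi'$ be the space of contact structures for which $F$ is a page and every $\partial F_i$ is positively transverse. For such a structure every $F_i$ is a ribbon, so $\Xi(F_\bullet)$ is open and closed in $\Xi'$ by Lemma~\ref{lem:open}. It is therefore enough to show that $\Xi'$ is weakly contractible.

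Let $\Lambda$ be the non-empty convex set of $1$--forms $\lambda$ on $F$ that are positive on every $\partial F_i$ and satisfy $d\lambda>0$. Let $\Omega$ be the space of contact forms with kernel in $\Xi'$ and restriction to $F$ in $\Lambda$. By Lemma~\ref{lem:open}, $\Omega$ is open in the space of $1$--forms on $M$. Hence the maps $\Omega\to\Xi'$ and $\Omega\to\Lambda$ are microfibrations. The first has non-empty convex fibres. By Proposition~\ref{prop:micro}, it remains to show that each fibre $\Omega_\lambda$ of the second is weakly contractible.

Extend $\lambda$ to a slight enlargement of $F$ and fix a tubular neighbourhood, on which we put $\alpha_0=dz+\lambda$. Consider a compact family $\alpha_s$ in $\Omega_\lambda$. Its Reeb fields are positively transverse to $F$. By uniqueness of tubular neighbourhoods, a family of isotopies fixing $F$ makes them equal to $\partial_z$ near $F$. Then $\alpha_s=\alpha_0$ on $F\times(-\varepsilon,\varepsilon)$, so $\alpha_s-\alpha_0$ vanishes to infinite order along $F$. Let $\kappa_\delta$ be a cut-off function at scale $\delta$, equal to $1$ near $F$. Then $\kappa_\delta(\alpha_s-\alpha_0)\to0$ in $C^\infty$ as $\delta\to0$, uniformly in $s$. Subtracting this form deforms the family within $\Omega_\lambda$ until $\alpha_s=\alpha_0$ on a fixed neighbourhood of $F$.

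Inside that neighbourhood, choose a standard neighbourhood $N$ of $F$ for $\alpha_0$. Adjust $\partial N$ by Legendrian realisation so that the complementary handlebody satisfies the hypotheses of Theorem~\ref{thm:FMP}. The contact forms that equal $\alpha_0$ near $N$ and are tight on this handlebody then form a weakly contractible subspace of $\Omega_\lambda$, and it contains the deformed family. The same subspace shows that $\Omega_\lambda$ is non-empty.
\end{proof}

Let $\T(M)$ be the space of pairs $(\xi,F)$ such that $F$ is a page of $\xi$. Order it by declaring $(\xi,F)<(\xi',F')$ when $\xi=\xi'$ and $F<F'$.

\begin{theorem}[cf.\ Theorem~\ref{thm:A}]\label{thm:A2}
The $\Diff(M)$--equivariant projections
\[
\Xi(M)\longleftarrow|\T(M)|\longrightarrow|\Fib(M)|
\]
are weak homotopy equivalences.
\end{theorem}

\begin{proof}
By Lemmas~\ref{lem:open} and~\ref{lem:cont}, the left map is a microfibration: a homotopy is lifted for a short time by keeping the pages fixed. Its fibre over $\xi$ is $|\Pg(M,\xi)|$, so it is a weak equivalence by Theorem~\ref{thm:B}.

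The space $N_p(\T(M))$ is open in $\Xi(M)\times N_p(\Fib(M))$. Its projection to $N_p(\Fib(M))$ is therefore a microfibration, and it is a weak equivalence by Lemma~\ref{lem:fibre}. A levelwise weak equivalence of semisimplicial spaces induces a weak equivalence of realisations \cite[Proposition~2.7]{GRW}, which handles the right map.
\end{proof}

On path components, these maps pair an open book with the contact structure that it supports. This completes the proof of Theorem~\ref{thm:A}.

\begin{remark}\label{rem:chi}
Theorems~\ref{thm:contr} and~\ref{thm:A2} remain true if we admit only fibre surfaces of negative Euler characteristic. Indeed, new pages enter the proof of Theorem~\ref{thm:contr} only through Proposition~\ref{prop:base}, and the page it provides may be stabilised twice more.
\end{remark}

\section{Abstract open books}\label{sec:abstract}

In this section all fibre surfaces have negative Euler characteristic. Recall that the morphisms of $\OB$ are the isotopy classes of stabilising embeddings.

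\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $M$ run over representatives of the oriented diffeomorphism classes of closed connected $3$--manifolds. By Gray's theorem, the homotopy orbit space of $\Diff(M)$ acting on $\Xi(M)$ is weakly equivalent to $\coprod_\xi B\Cont(M,\xi)$, with one term for each orbit. By Theorem~\ref{thm:A2} and Remark~\ref{rem:chi}, it is also weakly equivalent to the homotopy orbit space of $|\Fib(M)|$. We identify the union of the latter spaces with $B\OB$.

Let $\mathcal{K}_p$ be the groupoid whose objects form the discrete set of pairs $(M,F_0<\dots<F_p)$. Its morphisms are the diffeomorphisms carrying one chain to another, with the $C^\infty$ topology. Since $\Diff(M)$ acts with local sections, $B\mathcal{K}_p$ is weakly equivalent to the union of the homotopy orbit spaces of the $N_p(\Fib(M))$, compatibly with face maps. So the space to be identified is the realisation of $p\mapsto B\mathcal{K}_p$.

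Let $\mathcal{G}_p$ be the groupoid of strings of $p$ composable morphisms in $\OB$. The realisation of $p\mapsto B\mathcal{G}_p$ is equivalent to $B\OB$. Indeed, for fixed $q$, the $q$--simplices of the nerves of the $\mathcal{G}_p$ form the nerve of the category of strings of $q$ isomorphisms in $\OB$, and that category is equivalent to $\OB$.

Forgetting $M$ defines functors $\mathcal{K}_p\to\mathcal{G}_p$ that commute with the face maps. They are essentially surjective by the facts recalled in Section~\ref{sec:stab}. It remains to show that they are weak equivalences on morphism spaces.

Restrict diffeomorphisms $(M,F_\bullet)\to(M',F'_\bullet)$ to $F_p$. This is a fibration onto the space of those diffeomorphisms $F_p\to F'_p$ that respect the chains and conjugate the monodromy of $F_p$ to that of $F_p'$. Because these extend to $M$, they also conjugate the monodromies of the smaller surfaces. The fibre is equivalent to the group of diffeomorphisms of a handlebody relative to its boundary, which is contractible \cite{Ha76,Ha83}.

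The space of all diffeomorphisms $F_p\to F'_p$ respecting the chains is the iterated pullback of the diagrams
\[
\Diff(F_i,F'_i)\longrightarrow\Emb(F_{i-1},\Int F'_i)\longleftarrow\Diff(F_{i-1},F'_{i-1}),
\]
in which the first map is a fibration. The outer spaces have contractible components, since the Euler characteristics are negative \cite{ES}. The components of the middle space that contain stabilising embeddings are also contractible. This follows from the fibration, as the group $\Diff(F_i\text{ rel }F_{i-1})$ has contractible components and injects into $\Diff(F_i)$ on $\pi_0$ \cite[Theorem~3.18]{FM}. Hence the pullback has weakly contractible components. They are indexed by the tuples of isotopy classes of diffeomorphisms $F_i\to F'_i$ that commute with the inclusions up to isotopy. The tuples that conjugate the monodromies are exactly the morphisms of $\mathcal{G}_p$.
\end{proof}

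Taking fundamental groups describes the contact mapping class group by generators and relations that involve only surfaces.

\begin{corollary}\label{cor:mcg}
Let $(S,\varphi)$ support $(M,\xi)$, with $\chi(S)<0$. Then $\pi_0\Cont(M,\xi)$ is the automorphism group of $(S,\varphi)$ in the groupoid obtained by formally inverting the morphisms of $\OB$. Every element has the form $e_2^{-1}e_1$ for two stabilising embeddings $e_1,e_2\colon(S,\varphi)\to(S',\varphi')$.
\end{corollary}

\begin{proof}
The groupoid is equivalent to the fundamental groupoid of $B\OB$, so the first statement follows from Theorem~\ref{thm:C}. Lemma~\ref{lem:square} reduces any zigzag of morphisms to the stated form.
\end{proof}

\end{document}
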